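\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\st}{{\rm st}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\coker}{{\rm coker}\,}
\newcommand{\codim}{{\rm codim}\,}
\title{Linear systems and branched coverings\\ in symplectic and contact geometry}
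\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that every closed integral symplectic manifold, of any dimension, is a symplectic branched covering of complex projective space, and that every closed cooriented contact manifold is a contact branched covering of the standard sphere. The same argument produces linear systems of every rank, among them tame hyperpencils. We make an approximately holomorphic map exactly holomorphic along its fibres by letting the local complex coordinates depend on the value of the map.
\end{abstract}
\tableofcontents

\section{Introduction}\label{sec:intro}

Donaldson's approximately holomorphic sections~\cite{Do1} let one imitate projective geometry on a closed symplectic manifold. Applications usually need a second step, in which an approximately holomorphic object is made exactly holomorphic for a nearby almost complex structure. For a smooth hypersurface, or for two that meet at a definite angle, this step is linear algebra. Cieliebak and Mohnke~\cite{CM} based their construction of Gromov-Witten invariants on it. Here we carry out this step for whole linear systems, where singularities cannot be avoided. The outcome is a symplectic version of Noether normalization in every dimension.

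Maps to $\CP^1$ were treated by Donaldson~\cite{Do2} and maps to $\CP^2$ by Auroux~\cite{Au2,Au3}. In particular, Auroux proved that integral symplectic $4$-manifolds are branched coverings of $\CP^2$; see also~\cite{AK}. For arbitrary $m$ he constructed approximately holomorphic maps to $\CP^m$ with generic holomorphic jets~\cite{Au4}. Near its critical points, however, such a map need not resemble a holomorphic one. Already $z^2+\eps\bar z$ has a circle of critical points and is not open. In the cases just mentioned the antiholomorphic terms are removed by hand, one normal form at a time. In high dimensions generic singularities have moduli, and to our knowledge the problem has remained open. So has Gompf's conjecture~\cite{Go1} on the existence of hyperpencils, which the above results prove in dimension at most six.
\medskip

To describe the results, let $\FS$ be the Fubini-Study form with area one on a line, and let $i$ denote the standard complex structure. A {\em symplectic branched covering} on a closed $2n$-manifold $X$ is a triple $(f,K,I)$. Here $f:X\to\CP^n$ is a smooth open map with finite fibres, $K$ is a smooth almost complex structure on $X$, and $I$ is a smooth complex structure on the bundle $f^*T\CP^n$, tamed by $\FS$, such that
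$$
   df\circ K=I\circ df.
$$
Thus $f$ is holomorphic for a structure on the target that depends on points of the domain, as it does for the curves in~\cite{CM}. A {\em deformation} is a smooth one-parameter family of such triples.

Let $(X^{2n},\om)$ be a closed connected symplectic manifold, $L\to X$ a complex line bundle whose real Chern class is $[\om]$, and $J$ a compatible almost complex structure.

\begin{theorem}\label{thm:cover}
For every sufficiently large integer $D$ there is a symplectic branched covering $(f,K,I)$ on $X$ such that $f^*[\FS]=D[\om]$ and $\om$ tames $K$. In particular, $f^*\FS+t\om$ is symplectic for all $t>0$. The critical set of $f$ is a union of symplectic submanifolds $R_r$ of codimension $2r^2$, $r\geq1$. Over the complement of its image, $f$ is an orientation preserving covering of degree $D^n\int_X\om^n$.
\end{theorem}

The next result, proved in Section~\ref{sec:indep}, says that these coverings are a complete invariant. Part (a) is an instance of an argument of Thurston~\cite{Th} and Gompf~\cite{Go1}.

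\begin{theorem}\label{thm:indep}
(a) For every symplectic branched covering $(f,K,I)$ there is a symplectic form in the class $f^*[\FS]$ which tames $K$. Its isotopy class depends only on the deformation class of $(f,K,I)$.

(b) The coverings constructed in Theorem~\ref{thm:cover} from isotopic symplectic forms, isomorphic line bundles and any two sets of auxiliary choices are deformation equivalent for all large $D$.
\end{theorem}

Since a symplectic form can be perturbed to a rational one and then rescaled, {\em a closed manifold is symplectic if and only if it is a symplectic branched covering of projective space}.

Theorem~\ref{thm:cover} is the case $m=n$ of the following statement, proved in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:linear}
Let $1\leq m\leq n$. There is a constant $C$ such that for all large $D$ one can find a section $s$ of $L^D\otimes\C^{m+1}$, with zero set $B$ and projectivization $f=[s]:X\setminus B\to\CP^m$, and smooth complex structures $K$ on $TX$ and $I$ on $f^*T\CP^m$ with the following properties.

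(a) We have $df\circ K=I\circ df$ and $\|K-J\|,\|I-i\|\leq CD^{-1/2}$. Near $B$ the covariant derivative $\nabla s$ is surjective and $K$-linear.

(b) Near each critical point there are smooth coordinates $z\in\C^n$ on $X$ and affine coordinates $b$ on $\CP^m$ in which $f(z)$ is the unique solution of
$$
   b=F(z,b).
$$
Here $F$ is smooth, holomorphic in $z$, and its real derivative in $b$ satisfies $\|\p_bF\|\leq CD^{-1/2}$.

(c) Each fibre contains only finitely many critical points. The set $R_r$ on which $df$ has complex rank $m-r$ is a symplectic submanifold of codimension $2r(n-m+r)$.
\end{theorem}

So every fibre is $K$-holomorphic, and its singularities are diffeomorphic to isolated complete intersection singularities. Where generic holomorphic singularities have no moduli we obtain more. A pair $(n,m)$ with $m\leq n$ lies in Mather's {\em nice dimensions}~\cite{Ma} if $m\leq5$, or $m=6$ and $n\neq8$, or $7\leq m\leq n\leq8$.

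\begin{theorem}\label{thm:models}
In the nice dimensions the map in Theorem~\ref{thm:linear} has the form $\Phi^{-1}\circ h\circ\Psi$ near each critical point. Here $h$ is a stable holomorphic germ, and $\Psi,\Phi$ are smooth charts in which $J$ and $i$ are $CD^{-1/2}$-close to the standard structures.
\end{theorem}

For $m=1$ these are the local models of Lefschetz pencils, and for $m=2$ they are Auroux's folds and cusps. The case $m=n-1$ of Theorem~\ref{thm:linear} gives the following; the definition is recalled in Section~\ref{sec:proof}.

\begin{cor}\label{cor:hyper}
For $n\geq2$ and all large $D$, the manifold $X$ carries a tame hyperpencil defined by sections of $L^D$, whose almost complex structure is globally defined and tamed by $\om$.
\end{cor}

Our last result, proved in Section~\ref{sec:contact}, extends to all dimensions a theorem of Giroux~\cite{Gi} on contact $3$-manifolds, though without his bound on the degree.

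\begin{theorem}\label{thm:contact}
Let $\alpha$ be a contact form on a closed manifold $M^{2n+1}$, and $\alpha_\st$ the standard contact form on $S^{2n+1}$. There is a smooth open map $\varphi:M\to S^{2n+1}$ with finite fibres such that $\varphi^*\alpha_\st+t\alpha$ is a contact form for all $t>0$. The critical set of $\varphi$ is a union of contact submanifolds of codimension $2r^2$, $r\geq1$.
\end{theorem}

The idea behind all these results is the following. Around each point $c\in X$, an approximately holomorphic map is close to a map $F_c$ that is holomorphic for some integrable complex structure. In general these structures cannot be glued. But a generic map has only finitely many critical points on each fibre. This allows us to choose, for $x$ near the critical set, a centre $c(x,b)$ close to $x$ which locally depends on the value $b$ alone. We then define a new map by solving
$$
   b=F_{c(x,b)}(x)
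$$
for $b$. Its differential is a complex linear map followed by an isomorphism close to the identity, whatever the singularity is.

\begin{remark}
One cannot ask for $I=i$ in Theorem~\ref{thm:cover}. In that case $K$ would be integrable on a dense set, hence everywhere, and $X$ would be projective. Note also that our normal forms are local on $X$. We assert nothing about the way in which different sheets of the discriminant meet.
\end{remark}

\begin{remark}\label{rem:caveat}
Gompf distinguishes almost complex structures that are tamed by $f^*\FS$ off the kernel of $df$ from compatible ones, which also preserve $f^*\FS$. Taming is what is needed to construct a symplectic form~\cite{Go1,Go2}. Corollary~\ref{cor:hyper} proves his conjecture in its tame form in all dimensions. We obtain compatible local structures only in dimension at most ten, see Remark~\ref{rem:compatible}.
\end{remark}

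\begin{remark}
The new step is Section~\ref{sec:fibre}. The transversality statement in Section~\ref{sec:sections} is essentially known from the work of Auroux~\cite{Au4} and Mohsen~\cite{Mo}, and the language of limits is taken from~\cite{Mo}. We include a short proof because we need it for families and on contact manifolds. Integrable structures near a finite set, depending smoothly on that set, appear in Voisin's construction of Hilbert schemes of almost complex $4$-manifolds~\cite{Vo}.
\end{remark}

\section{Jets}\label{sec:jets}

Fix $1\leq m\leq n$. Let $\PP^\ell=\PP^\ell(n,m)$ be the space of polynomial maps $\C^n\to\C^m$ of degree at most $\ell$. For a holomorphic map $h$, let $j^\ell h(z)\in\PP^\ell$ be the Taylor polynomial of $h(z+\cdot)$. We consider three properties of a holomorphic germ $h:(\C^n,0)\to\C^m$.
\begin{itemize}
\item[(G1)] The fibre $h^{-1}(h(0))$ contains no critical point near $0$, except possibly $0$.
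\item[(G2)] The linear map
\begin{gather*}
   \Theta_h:\C^n\oplus\End(\C^m)\oplus\End(\C^n)\to\Hom(\C^n,\C^m),\\
   (v,a,a')\mapsto\p_v dh(0)+a\,dh(0)+dh(0)\,a'
\end{gather*}
is surjective. Equivalently, $dh$ is transverse at $0$ to the manifold of matrices of the same rank as $dh(0)$.
\item[(G3)] The germ is {\em stable}: every holomorphic germ $(\C^n,0)\to\C^m$ can be written as $dh\cdot\xi-\eta\circ h$ with germs of holomorphic vector fields $\xi$ and $\eta$.
\end{itemize}
All three are invariant under holomorphic changes of coordinates and hold for submersions. We use the following results from singularity theory. The first is due to Tougeron and the others to Mather~\cite{Ma}; see~\cite{Wa,MN} for the holomorphic case.

{\bf Fact 1. }The $\ell$-jets of the germs violating (G1) lie in an algebraic subset of $\PP^\ell$ whose codimension tends to infinity with $\ell$.

{\bf Fact 2. }Stability is an open condition on the $(m+1)$-jet. If $h$ is stable, then every holomorphic unfolding of $h$ is trivial. Moreover, every germ with vanishing $(m+1)$-jet equals $dh\cdot\xi-\eta\circ h$ for vector fields with $\xi(0)=0$ and $\eta(h(0))=0$.

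{\bf Fact 3. }The space $\PP^\ell$ is partitioned into smooth locally closed subvarieties, the contact classes. For $\ell\geq m+1$, a germ $h$ is stable if and only if $j^\ell h$ is transverse at $0$ to the class of $j^\ell h(0)$. In the nice dimensions and for large $\ell$, finitely many classes cover the complement of an algebraic subset of codimension greater than $n$.

\begin{lemma}\label{lem:open}
If $h$ has one of the properties (G1)--(G3), then for some $k$ so does every germ whose $k$-jet is sufficiently close to that of $h$.
\end{lemma}

\begin{proof}
Only (G1) needs an argument. In the local ring $(\mathcal O,\mathfrak m)$ of $\C^n$ at $0$, let $\mathfrak a$ be the ideal generated by the components of $h-h(0)$ and the $m\times m$ minors of $dh$. By the Nullstellensatz, (G1) means that $\dim\mathcal O/\mathfrak a<\infty$. By Nakayama's lemma this holds if and only if $\dim\mathcal O/(\mathfrak a+\mathfrak m^k)<k$ for some $k$. The last inequality is an open condition on the $k$-jet.
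\end{proof}

\begin{lemma}\label{lem:codim}
Let $W\subset\PP^\ell$ be a smooth locally closed subvariety. Let $W^\#$ be the constructible set of those $p\in\PP^{\ell+1}$ for which $j^\ell p(0)\in W$ and $j^\ell p$ is not transverse to $W$ at $0$. Then $\codim W^\#\geq n+1$.
\end{lemma}

\begin{proof}
We use induction on $\ell$, starting from the trivial case $\PP^{-1}=0$. Partitioning $W$ into finitely many smooth subvarieties can only enlarge the set in question. So by generic smoothness we may assume that truncation maps $W$ submersively onto a smooth subvariety $W'\subset\PP^{\ell-1}$.

For $p\in W^\#$ there is a linear form $\lambda\neq0$ on $\PP^\ell$ which vanishes on the tangent space of $W$ at $j^\ell p(0)$ and satisfies
\begin{equation}\label{eq:conormal}
   \lambda(\p_1p)=\dots=\lambda(\p_np)=0.
\end{equation}
If $\lambda$ vanishes on the homogeneous polynomials of degree $\ell$, then it comes from a conormal vector of $W'$. In this case $j^\ell p(0)\in(W')^\#$ and the induction hypothesis applies.

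Otherwise the restriction of $\lambda$ to degree $\ell$ is $q\mapsto\sum_a\lambda_a(\p)q_a$, with homogeneous polynomials $\lambda_a(\zeta)$ that are not all zero. The $n$ tuples $(\zeta_j\lambda_a)_a$ are linearly independent. Hence~\eqref{eq:conormal} imposes $n$ independent affine conditions on the part of $p$ of degree $\ell+1$. The pairs $(j^\ell p(0),[\lambda])$ vary in a space of dimension $\dim\PP^\ell-1$. So these $p$ form a set of dimension at most $\dim\PP^{\ell+1}-n-1$.
\end{proof}

\begin{definition}
A germ $h:(\C^n,0)\to\C^{m+1}$ is {\em good} if either $h(0)=0$ and $dh(0)$ is surjective, or $h(0)\neq0$ and the germ $[h]$ with values in $\CP^m$ satisfies (G1), (G2) and, in the nice dimensions, (G3).
\end{definition}

Goodness is preserved by changes of coordinates in $\C^n$ and by multiplication with a nowhere vanishing holomorphic function. It is open in the sense of Lemma~\ref{lem:open}.

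\begin{prop}\label{prop:Z}
For some $\ell$ there is an algebraic subset $Z\subset\PP^\ell(n,m+1)$ of codimension at least $n+1$ such that every germ with $j^\ell h(0)\notin Z$ is good.
\end{prop}

\begin{proof}
The jets with $h(0)=0$ and $dh(0)$ not surjective have codimension $(m+1)+(n-m)=n+1$. Where $h(0)\neq0$, passing from the jet of $h$ to that of $[h]$ is an algebraic submersion. So it suffices to bound the codimension for germs with values in $\C^m$ and to take Zariski closures. For (G1) use Fact 1. For (G2) apply Lemma~\ref{lem:codim} to the rank strata in $\PP^1$. For (G3) apply it to the finitely many classes in Fact 3.
\end{proof}

\section{Asymptotically holomorphic sections}\label{sec:sections}

{\bf Conventions. }
Equip $L$ with a Hermitian connection of curvature $-2\pi i\om$. Put $\eps:=D^{-1/2}$ and measure everything on $X$ in the metric $g_D:=D\om(\cdot,J\cdot)$. Most objects below are sequences indexed by $D$. We suppress the index and assume that $D$ is large. Constants never depend on $D$. A sequence is {\em bounded} if it is bounded in $C^k$ for each $k$, uniformly in $D$. It is $O(\eps)$ if it is $\eps$ times a bounded sequence. For a family, these bounds include derivatives with respect to the parameters. A section $s$ of $L^D\otimes\C^{m+1}$ is {\em asymptotically holomorphic} if it is bounded and $\pb s=O(\eps)$.

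{\bf Limits. }
Moser's argument, applied to the exponential maps, gives a smooth family of symplectic embeddings $\psi_c$, $c\in X$, of a ball in $T_cX$ into $X$, with $\psi_c(0)=c$ and $d\psi_c(0)=1$. A $g_D$-unitary frame of $T_cX$ turns $\psi_c$ into a chart with coordinates $z\in\C^n$, defined on a ball whose radius is proportional to $\eps^{-1}$. In this chart $J$ is a fixed smooth function of $(c,\eps z)$ that equals $i$ at $z=0$. In the radial trivialization of $L^D$ we have
$$
   \nabla=d-\frac\pi2\sum_j(\bar z_jdz_j-z_jd\bar z_j),
$$
so the section $e^{-\pi|z|^2/2}$ is holomorphic with respect to $i$. Define the {\em local representative} of a section $s$ by
$$
   s^c(z):=e^{\pi|z|^2/2}\,s(\psi_c(z)).
$$
Let $s$ be asymptotically holomorphic. For any $D_k\to\infty$, points $c_k\in X$ and frames, a subsequence of $s^{c_k}$ converges in $C^\infty_{\rm loc}$ to a holomorphic map $h:\C^n\to\C^{m+1}$. We call $h$ a {\em limit} of $s$. By a diagonal argument the set of limits is compact.

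Suppose that the $c_k$ are replaced by points at bounded distance. Along a subsequence, the changes of charts converge to an affine unitary map. The changes of trivialization converge as well, since they relate bounded unitary connections. So $h$ changes by an affine change of coordinates and a nowhere vanishing holomorphic factor.

We also allow bounded families $s_\tau$, $\tau\in[0,1]$, that are asymptotically holomorphic for a smooth path $J_\tau$. Their limits are taken along arbitrary sequences $\tau_k$.

\begin{definition}
An asymptotically holomorphic section or family is {\em admissible} if all its limits are good at every point.
\end{definition}

\begin{lemma}\label{lem:adm-open}
If $s$ is admissible, then there are $k$ and $\delta>0$ such that every asymptotically $J$-holomorphic family within $C^k$-distance $\delta$ of $s$ is admissible.
\end{lemma}

\begin{proof}
By moving the centres $c_k$ we see that it suffices to test goodness at the origin. Now use the compactness of the set of limits of $s$ and Lemma~\ref{lem:open}.
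\end{proof}

{\bf Existence. }
We use the Lov\'asz local lemma in the following form~\cite{AS}. Consider finitely many events of probability at most $q$, each independent of the collection of all but at most $d$ of the others. If $eq(d+1)\leq1$, then with positive probability none of them occurs.

\begin{prop}\label{prop:exist}
Let $s_\tau$ be an asymptotically holomorphic family. There is an asymptotically holomorphic family $\sigma_\tau$, as small as we wish in any given $C^k$-norm, such that $s_\tau+\sigma_\tau$ is admissible. In particular, admissible sections exist.
\end{prop}

\begin{proof}
Let $\ell$ and $Z$ be as in Proposition~\ref{prop:Z}. Choose a uniformly separated set $\Gamma\subset X$, and at each $p\in\Gamma$ a bounded path of $J_\tau$-unitary frames, such that for every $\tau$ the sets $\psi_p(\{|z|\leq1\})$ cover $X$. A ball of radius $R\geq1$ contains at most $CR^{2n}$ points of $\Gamma$.

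Fix a cutoff function $\beta$ with small support which equals $1$ near $0$. For $w\in\PP^\ell(n,m+1)$ define in the chart at $p$ the section
$$
   \sigma_{p,w}:=\beta(\eps z)\,w(z)\,e^{-\pi|z|^2/2}.
$$
The tensor $J_\tau-i$ and each of its derivatives are at most $C\eps(1+|z|)$. Hence each derivative of $\sigma_{p,w}$ and of $\eps^{-1}\pb\sigma_{p,w}$ is at most $C|w|e^{-d(p,\cdot)}$. For any choice of $w_p$ with $|w_p|\leq\delta$, the sum $\sigma_\tau:=\sum_p\sigma_{p,w_p}$ is therefore asymptotically holomorphic, with $C^k$-norm at most $C\delta$. Fix a small $\delta$, and choose the $w_p$ independently and uniformly in the ball of radius $\delta$.

Let $R\geq1$ and $0<\eta<1$. Let $u_p(z,\tau)$ be the local representative at $p$ of
$$
   s_\tau+\sum_{d(p,p')\leq R}\sigma_{p',w_{p'}},
$$
and let $j^\ell u_p$ be its jet formed with the derivatives $\p/\p z_j$ alone. Let $E_p$ be the event that $j^\ell u_p(z,\tau)$ is $\eta$-close to $Z$ for some $|z|\leq1$ and some $\tau$.

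The map $j^\ell u_p$ is bounded and Lipschitz, uniformly in $R$. So on $E_p$ it is $C\eta$-close to $Z$ at a point of a fixed $\eta$-net with at most $C\eta^{-2n-1}$ points $(z,\tau)$. For fixed $(z,\tau)$ and fixed $w_{p'}$, $p'\neq p$, the jet equals $w_p(z+\cdot)$ plus a constant. This is a volume preserving function of $w_p$. Within a fixed ball, the $C\eta$-neighbourhood of $Z$ has volume at most $C'\eta^{2n+2}$, see~\cite{Wo}. Hence $E_p$ has probability at most $C_1\eta$, with $C_1$ independent of $R$.

The event $E_p$ is independent of the collection of all $E_{p'}$ with $d(p,p')>2R$. Take $\eta:=R^{-2n}/C_2$ with a large constant $C_2$. By the local lemma we can choose the $w_p$ so that no $E_p$ occurs. The terms with $d(p,p')>R$ change the jets on $\{|z|\leq1\}$ by at most $Ce^{-R/2}$. We fix $R$ so large that this is less than $\eta/2$. Then every limit of $s_\tau+\sigma_\tau$ with centres in $\Gamma$ is good on $\{|z|\leq1\}$. By a change of centres, every limit is good everywhere.
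\end{proof}

\section{Fibrewise holomorphic maps}\label{sec:fibre}

This section contains the main construction. We state the hypotheses so that they also cover the contact case. For a linear map $A$, let $\nu(A)$ be the inverse of the least norm of a right inverse, and $\nu(A):=0$ if $A$ is not surjective. This is a Lipschitz function of $A$.

{\bf The setting. }
We assume the following.
\begin{itemize}
\item[(S1)] $X^{2n}$ is a closed manifold with metrics $g_D$ and orthogonal almost complex structures $J$, which may depend on $D$. The curvature and $J$ are bounded, and the injectivity radius is bounded below.
\item[(S2)] We are given a bounded family of embeddings $\psi_c$, $c\in X$, of a ball of fixed radius in $T_cX$ into $X$, with $\psi_c(0)=c$, $d\psi_c(0)=1$ and $\psi_c^*J=J(c)+O(\eps)$.
\item[(S3)] $N$ is $\CP^m$ or the Hopf manifold $(\C^m\setminus0)/e^{2\pi\Z}$, with $m\leq n$ and a fixed Hermitian metric. For $y\in N$, let $\phi_y$ be the standard affine chart from a ball in $T_yN$ to $N$, with $\phi_y(0)=y$ and $d\phi_y(0)=1$.
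\item[(S4)] $f:U\to N$ is a bounded map on an open set $U\subset X$ with $\pb f=O(\eps)$. Put $\nu(x):=\nu(df_x)$. There are constants $\kappa_0,r_0>0$ such that $V:=\{\nu\leq\kappa_0\}$ is compact and its $r_0$-neighbourhood lies in $U$.
\end{itemize}
Let $B(r)$ denote the ball of radius $r$ about the origin. Fix $r_1>0$ so small that for all $c$ within distance $r_1$ of $V$, the chart $\psi_c$ is $2$-bi-Lipschitz on $B(10r_1)$ and $f\circ\psi_c$ maps this ball well inside the range of $\phi_{f(c)}$. We also require balls of radius $r_1$ in $X$ to be convex and small enough for the Riemannian centre of mass~\cite{Ka}. The centre of mass of weighted points in such a ball lies in that ball. It is a smooth function of the points and weights, with uniform bounds. Put $r_2:=r_1/20$.

A {\em limit} of $f$ is a $C^\infty$-limit of maps $f\circ\psi_{c_k}$ on $B(r_1)$, with $c_k\in V$ and $D_k\to\infty$. Limits are holomorphic.

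{\bf Holomorphic approximation. }
Let $P$ be the orthogonal projection in $L^2(B(r_1))$ onto the holomorphic polynomials of degree at most $D$. It commutes with unitary changes of coordinates.

\begin{lemma}\label{lem:approx}
Let $u_c$ be a bounded family of vector valued functions on $B(r_1)$ with $\pb u_c=O(\eps)$. Then $Pu_c=u_c+O(\eps)$ on $B(r_1/2)$.
\end{lemma}

\begin{proof}
Let $P_\infty$ be the projection onto all holomorphic $L^2$-functions. H\"ormander's estimate~\cite{Ho} gives $\|u-P_\infty u\|_{L^2}\leq C\|\pb u\|_{L^2}$. By interior elliptic estimates, all derivatives of $u_c-P_\infty u_c$ on $B(r_1/2)$ are of order $\eps$. The polynomial $Pu$ is the Taylor polynomial of $P_\infty u$. By Cauchy's estimates, their difference on $B(r_1/2)$ is exponentially small in $D$. Both projections commute with derivatives in $c$.
\end{proof}

For $c$ within distance $r_1$ of $V$, define on $\psi_c(B(r_1/2))$ the map
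$$
   F_c:=\phi_{f(c)}\circ P\bigl(\phi_{f(c)}^{-1}\circ f\circ\psi_c\bigr)\circ\psi_c^{-1}.
$$
It is holomorphic in the chart $\psi_c$. By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:v}
   F_c(x)=\phi_{f(x)}\bigl(v(c,x)\bigr),\qquad v=O(\eps).
\end{equation}
In particular, the derivatives of $F_c(x)$ with respect to $c$ are of order $\eps$.

{\bf Centre functions. }
For $0<\kappa\leq\kappa_0$ put
$$
   \Om_\kappa:=\{(x,b)\in U\times N\mid\nu(x)<\kappa,\ d(f(x),b)<\kappa\}.
$$

\begin{definition}
A {\em centre function} of width $\kappa$ is a bounded map $c:\Om_\kappa\to X$ such that $d(c(x,b),x)\leq3r_2$ and $\p_xc=0$.
\end{definition}

\begin{lemma}\label{lem:centre}
If all limits of $f$ satisfy (G1) at every point, then there is a centre function whose width is independent of $D$.
\end{lemma}

\begin{proof}
For $p\in V$ put $q_p(x):=\nu(x)+d(f(x),f(p))$. We claim that there is a $\delta\in(0,r_2/4)$ with the following property. For large $D$ and each $p\in V$ there is a radius $r_p\in[r_2/2,r_2]$ such that
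\begin{equation}\label{eq:shell}
   q_p\geq4\delta\quad\text{on the shell}\quad S_p:=\psi_p\bigl(\{r_p-\delta\leq|z|\leq r_p+\delta\}\bigr).
\end{equation}
Otherwise there are $\delta_k\to0$, $D_k\to\infty$ and $p_k\in V$ for which no radius works. Along a subsequence, $f\circ\psi_{p_k}$ converges to a limit $h$ and the metrics converge. So $q_{p_k}\circ\psi_{p_k}$ converges uniformly on $B(2r_2)$ to a continuous function. Its zeros are the critical points of $h$ in $h^{-1}(h(0))$, and by (G1) there are finitely many. The limit function is therefore bounded away from zero near some sphere of radius in $[r_2/2,r_2]$. This radius works for large $k$, a contradiction.

Let $\Lambda\geq1$ be a bound for $|df|$ and put $\kappa:=\min(\kappa_0,\delta/2\Lambda)$. Let $\Gamma$ be a maximal $\kappa$-separated subset of $V$. For $p\in\Gamma$ choose bounded cutoff functions $\chi_p:X\to[0,1]$ and $\beta_p:N\to[0,1]$ as follows. The function $\chi_p$ equals $1$ on $\psi_p(B(r_p-\delta))$ and vanishes outside $\psi_p(B(r_p+\delta))$. The function $\beta_p$ equals $1$ within distance $\delta$ of $f(p)$ and vanishes beyond distance $2\delta$.

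Let $(x,b)\in\Om_\kappa$. Some $p\in\Gamma$ is within distance $\kappa$ of $x$. For this $p$ we have $\chi_p(x)=1$ and $d(b,f(p))\leq\kappa+\Lambda\kappa\leq\delta$, so $\beta_p(b)=1$. Hence the weights
$$
   \rho_p(x,b):=\frac{\chi_p(x)\beta_p(b)}{\sum_{p'}\chi_{p'}(x)\beta_{p'}(b)}
$$
are well defined and bounded on $\Om_\kappa$. They vanish unless $d(p,x)\leq3r_2$, so a bounded number of them are nonzero at each point.

If $\beta_p(b)\neq0$, then $q_p(x)\leq2\kappa+2\delta\leq3\delta$. By~\eqref{eq:shell} we have $x\notin S_p$, and thus $d\chi_p(x)=0$. It follows that $\p_x\rho_p=0$ on $\Om_\kappa$. We define $c(x,b)$ as the centre of mass of the points $p$ with the weights $\rho_p(x,b)$.
\end{proof}

{\bf The fixed point equation. }

\begin{prop}\label{prop:straight}
Suppose that all limits of $f$ satisfy (G1) at every point. Then there are a constant $\kappa_1>0$ and a map $\tilde f=f+O(\eps)$ on $U$, equal to $f$ outside $V$, with the following property. Near each $x_0$ with $\nu(x_0)<\kappa_1$ there are coordinates $z$ centred at $x_0$ such that
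\begin{equation}\label{eq:normal}
   \tilde f=F(z,\tilde f)
\end{equation}
in the chart $\phi_{f(x_0)}$. Here $F(z,b)={\bf F}(z,\gamma(b))$, where ${\bf F}$ is holomorphic in all variables and $\gamma$ is a smooth map to some $\C^k$. Moreover,
\begin{equation}\label{eq:est}
   z=\psi_{x_0}^{-1}+O(\eps),\qquad F(z,b)=f\circ\psi_{x_0}(z)+O(\eps).
\end{equation}
\end{prop}

The neighbourhood of $x_0$ may depend on $D$. The estimates~\eqref{eq:est} are pointwise bounds on all derivatives, uniform in $x_0$ and $D$. In particular, $\p_bF=O(\eps)$.

\begin{proof}
Let $c$ be a centre function of width $\kappa$ and put $\kappa_1:=\kappa/3$. Since $\nu$ is uniformly Lipschitz near $V$, there is a bounded function $\theta:U\to[0,1]$ that equals $1$ where $\nu\leq\kappa_1$ and $0$ where $\nu\geq2\kappa_1$. On $\Om_\kappa$ define
$$
   G(x,b):=\phi_{f(x)}\bigl(\theta(x)\,v(c(x,b),x)\bigr).
$$
As $c$ is bounded, \eqref{eq:v} gives $G(x,b)=f(x)+O(\eps)$. So $G(x,\cdot)$ is a contraction of a fixed small closed ball around $f(x)$. Let $\tilde f(x)$ be its fixed point. By the implicit function theorem, $\tilde f$ is smooth and $\tilde f=f+O(\eps)$. It equals $f$ where $\theta=0$, and we extend it by $f$ to all of $U$.

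Let $\nu(x_0)<\kappa_1$ and $b_0:=\tilde f(x_0)$. On a small product neighbourhood of $(x_0,b_0)$ we have $\theta=1$ and $c(x,b)=c(b)$. There
\begin{equation}\label{eq:fixed}
   \tilde f(x)=b\iff F_{c(b)}(x)=b.
\end{equation}
It remains to replace the charts $\psi_{c(b)}$ by a single one. The map $\psi_{x_0}^{-1}\circ\psi_c$ is holomorphic up to $O(\eps)$. By Lemma~\ref{lem:approx},
$$
   \zeta_c:=P(\psi_{x_0}^{-1}\circ\psi_c)\circ\psi_c^{-1}=\psi_{x_0}^{-1}+O(\eps),
$$
including derivatives in $c$. Put
$$
   z(x):=\zeta_{c(\tilde f(x))}(x),\qquad F(\cdot,b):=F_{c(b)}\circ\zeta_{c(b)}^{-1}.
$$
Then~\eqref{eq:est} holds. So $z$ is a chart near $x_0$, which we centre by a translation of size $O(\eps)$. Equation~\eqref{eq:fixed} becomes~\eqref{eq:normal}.

Finally, $F_c\circ\psi_c$ is the projection to $N$ of a polynomial map of degree at most $D$, and $\zeta_c\circ\psi_c$ is such a polynomial map as well. Let $\gamma(b)$ be the list of their coefficients for $c=c(b)$, in smooth local frames. Then $F(z,b)$ is a holomorphic function of $z$ and $\gamma(b)$.
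\end{proof}

Differentiating~\eqref{eq:normal} gives
\begin{equation}\label{eq:df}
   d\tilde f=(1-\p_bF)^{-1}\circ A\circ dz,\qquad A(x):=\p_zF\bigl(z(x),\tilde f(x)\bigr).
\end{equation}
The matrix $A(x)$ is complex linear.

{\bf Linear algebra. }
The second part of the next lemma is a variant of a splicing argument in~\cite{Go1}.

\begin{lemma}\label{lem:linear}
Let $T:(E,J)\to(E',i)$ be a smooth real linear map of Hermitian vector bundles.

(a) Suppose that $\nu(T)$ is bounded below by a positive constant and that the antilinear part of $T$ has norm at most $C\eps$. Then there is a smooth complex structure $K$ on $E$ with $TK=iT$ and $\|K-J\|\leq C'\eps$.

(b) Suppose that over each set of an open cover there are smooth complex structures $K_j,I_j$, which are $C\eps$-close to $J,i$ and satisfy $TK_j=I_jT$. Then there is such a pair over the whole base, with a constant $C'$ depending only on $C$.
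\end{lemma}

\begin{proof}
(a) Let $T'$ and $T''$ be the linear and antilinear parts of $T$. The automorphism $Q:=1+T'^*(T'T'^*)^{-1}T''$ is close to the identity and satisfies $T=T'Q$. Take $K:=Q^{-1}JQ$.

(b) With a partition of unity put $K':=\sum\rho_jK_j$ and $I':=\sum\rho_jI_j$. Then $TK'=I'T$. Define $K:=K'(-K'^2)^{-1/2}$ and $I:=I'(-I'^2)^{-1/2}$, using the power series of the inverse square root at the identity. These are complex structures, and $T$ still intertwines them.
\end{proof}

\begin{cor}\label{cor:straight}
Suppose that all limits of $f$ satisfy (G1) and (G2) at every point. Then $\tilde f$ has the following properties.

(a) There are smooth complex structures $K$ on $TU$ and $I$ on $\tilde f^*TN$, which are $C\eps$-close to $J$ and $i$, such that $d\tilde f\circ K=I\circ d\tilde f$.

(b) Every critical point is isolated among the critical points of its fibre. If $m=n$, then $\tilde f$ is open and has discrete fibres.

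(c) The set $R_r$ on which $d\tilde f$ has complex rank $m-r$ is a submanifold of codimension $2r(n-m+r)$. Its tangent spaces are $C\eps$-close to $J$-complex subspaces.
\end{cor}

\begin{proof}
(a) Where $\nu>\kappa_1/2$ we apply Lemma~\ref{lem:linear} (a). Near a point with $\nu<\kappa_1$ we take the pair
$$
   z^*i,\qquad(1-\p_bF)^{-1}\,i\,(1-\p_bF),
$$
which is intertwined by $d\tilde f$ in view of~\eqref{eq:df}. Lemma~\ref{lem:linear} (b) patches these pairs together.

(b) Let $x_0$ be a critical point of $\tilde f$. Then $\nu(x_0)\leq C\eps$, so Proposition~\ref{prop:straight} applies. Put $b_0:=\tilde f(x_0)$ and $h:=F(\cdot,b_0)$. By~\eqref{eq:est}, along any sequence of critical points with $D\to\infty$, the Taylor coefficients of $h$ subconverge to those of a limit of $f$. By Lemma~\ref{lem:open}, for large $D$ all these germs $h$ satisfy (G1) and (G2). For the same reason, $\nu(\Theta_h)$ is bounded below by a positive constant.

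By~\eqref{eq:fixed} and~\eqref{eq:df}, the maps $\tilde f$ and $h$ have the same fibre over $b_0$ near $x_0$, with the same critical points on it. This proves the first assertion.

If $m=n$, then all points of the analytic set $h^{-1}(b_0)$ near $0$, other than $0$, are regular and hence isolated. So $0$ is isolated too, and the local degree of $h$ at $0$ is positive. Therefore $F(z,b)=b$ has a solution $z$ near $0$ for every $b$ near $b_0$. So $\tilde f$ is open at $x_0$.

(c) Let $x_0\in R_r$. Split $\C^n$ and $\C^m$ orthogonally so that the second summands are $\ker A(x_0)$ and $\coker A(x_0)$. In the corresponding block form of $A$, the block $A_{11}$ is invertible near $x_0$. There $R_r$ is the zero set of
\begin{equation}\label{eq:schur}
   T:=A_{22}-A_{21}A_{11}^{-1}A_{12}\in\Hom\bigl(\ker A(x_0),\coker A(x_0)\bigr),
\end{equation}
and $dT=dA_{22}$ at $x_0$. By~\eqref{eq:est}, the derivative $dA(x_0)$ is $C\eps$-close to the complex linear map $v\mapsto\p_vdh(0)$. The other two terms of $\Theta_h$ have vanishing $22$-block. Hence $dT(x_0)$ is $C\eps$-close to a complex linear map whose $\nu$ is at least $\nu(\Theta_h)$. So $T$ is a submersion at $x_0$, and the kernel of $dT(x_0)$ is $C\eps$-close to a complex subspace.
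\end{proof}

\section{Proof of existence}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $s$ be an admissible section, as provided by Proposition~\ref{prop:exist}, and put $f:=[s]$. There is an $\eta>0$ such that $\nu(\nabla s)\geq\eta$ wherever $|s|\leq\eta$. Otherwise some limit would vanish at $0$ without being a submersion there.

Up to a constant factor, $df$ is the component of $\nabla s$ orthogonal to $s$, divided by $|s|$. So there is a constant $\kappa_0>0$ such that $\nu(df)>\kappa_0$ wherever $0<|s|\leq\eta$. Since $|s|$ is uniformly Lipschitz, (S1)--(S4) hold with $U:=\{|s|>\eta/2\}$ and the charts of Section~\ref{sec:sections}. The limits of $f$ are projectivizations of limits of $s$, so they satisfy (G1) and (G2).

Let $\tilde f$ be the map of Proposition~\ref{prop:straight}, extended by $f$ to the complement of $B=s^{-1}(0)$. It is the projectivization of the section $\tilde s$ obtained by projecting $s$ orthogonally onto the line $\tilde f(x)$, and $\tilde s=s$ on $\{|s|\leq\eta\}$.

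On $\{|s|<\eta\}$, Lemma~\ref{lem:linear} (a) gives a structure $K_0$ for which $\nabla s$ is complex linear. Then $df\circ K_0=i\circ df$ there. We patch $(K_0,i)$ with the pair of Corollary~\ref{cor:straight} (a), using Lemma~\ref{lem:linear} (b). This leaves $K_0$ unchanged near $B$ and proves (a) for $\tilde s$. Part (b) is Proposition~\ref{prop:straight}. Part (c) follows from Corollary~\ref{cor:straight}, because the critical set is compact and subspaces close to complex ones are symplectic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $m=n$ in Theorem~\ref{thm:linear}. As $\nabla s$ cannot be surjective, $B$ is empty and $f^*\mathcal O(1)\cong L^D$. The map $f$ is open with finite fibres by Corollary~\ref{cor:straight} (b). For large $D$, the forms $\om$ and $\FS$ tame $K$ and $I$. Hence $f$ preserves orientations at regular points, and $f^*\FS+t\om$ tames $K$ for $t>0$. The degree is $\int_Xf^*\FS^n=D^n\int_X\om^n$.
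\end{proof}

{\bf Hyperpencils. }
Following~\cite{Go1}, a {\em tame hyperpencil} on a closed oriented $2n$-manifold consists of a finite set $B$ and a smooth map $f:X\setminus B\to\CP^{n-1}$ with the following properties.
\begin{itemize}
\item[(H1)] Near each point of $B$, the map $f$ is the projection $\C^n\setminus0\to\CP^{n-1}$ in oriented coordinates.
\item[(H2)] Near each critical point $x$ there is an almost complex structure $K$ with $f^*\FS(v,Kv)>0$ for all $v\notin\ker df$. The limits at $x$ of kernels of $df$ at regular points span a subspace of $\ker df_x$ of real codimension at most two.
\item[(H3)] The closure of each fibre contains finitely many critical points, and each component of their complement meets $B$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
Take $m=n-1$ in Theorem~\ref{thm:linear}. In a local trivialization of $L^D$, the section $s$ itself provides the coordinates in (H1).

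The first part of (H2) holds because $\FS$ tames $I$. For the second part, let $T_0:\ker A(x_0)\to\coker A(x_0)$ be a complex linear surjection. Its kernel can be any complex line. The map~\eqref{eq:schur} is a submersion, so there are points $x_t\to x_0$ with $T(x_t)=tT_0$. These points are regular for $t>0$, and $\ker A(x_t)\to\ker T_0$. So the limits fill the whole kernel.

For (H3), consider the closure $\Sigma$ of a component. By Theorem~\ref{thm:linear} (b), near each critical point it is a union of branches of an analytic curve. So $\Sigma$ is a $2$-cycle, and $\om(\Sigma)>0$ because it is $K$-holomorphic. If $\Sigma$ were disjoint from $B$, then a component of $s$ would trivialize $L^D$ over it. This would give $\om(\Sigma)=0$.
\end{proof}

\begin{remark}\label{rem:compatible}
Near a point of $R_1$, a compatible structure can be found as follows. Choose a $K$-invariant subbundle $V_1$ that is complementary to $\ker df$ at the given point. Then $W_1:=df(V_1)$ is $I$-invariant, hence symplectic. Let $W_2$ be its symplectic complement and $V_2:=df^{-1}(W_2)$. Put a compatible structure on $W_1$ and transport it to $V_1$. On $V_2\cong TX/V_1$ and $W_2\cong f^*T\CP^{n-1}/W_1$ take the quotient structures. The latter is compatible, since $W_2$ has real rank two and both orientations agree. For hyperpencils the set $R_2$ has codimension $12$, so this covers all critical points if $\dim X\leq10$.
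\end{remark}

\section{Local models}\label{sec:models}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
Consider a critical point $x_0$ of $\tilde f$ and the normal form~\eqref{eq:normal}. Translate the coordinates so that $\tilde f(x_0)=0$, and write $F_b:=F(\cdot,b)$ and $h:=F_0$. The limits of $f$ are stable. As in the proof of Corollary~\ref{cor:straight} (b), for large $D$ the $(m+2)$-jets of all these germs $h$ lie in a fixed compact set of stable jets.

By Fact 2 the holomorphic unfolding ${\bf F}$ of $h$ is trivial. Substituting $\gamma(b)$, we obtain local biholomorphic maps $\Psi_b$ and $\Phi_b$, depending smoothly on $b$ and equal to the identity for $b=0$, such that
\begin{equation}\label{eq:trivial}
   \Phi_b\circ F_b=h\circ\Psi_b.
\end{equation}
Let $b_1,\dots,b_{2m}$ be real coordinates. Let $\xi_j$ and $\eta_j$ be the derivatives of $\Psi_b$ and $\Phi_b$ with respect to $b_j$ at $b=0$. They solve
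\begin{equation}\label{eq:infinitesimal}
   dh\cdot\xi_j-\eta_j\circ h=\p_{b_j}F|_{b=0}.
\end{equation}
We claim that we can arrange $|\xi_j(0)|+|\eta_j(0)|\leq C\eps$.

The map $(\xi,\eta)\mapsto dh\cdot\xi-\eta\circ h$ induces a surjection on $(m+1)$-jets. This surjection depends continuously on the $(m+2)$-jet of $h$, so it has a uniformly bounded right inverse. The right hand side of~\eqref{eq:infinitesimal} is $O(\eps)$. Hence there are polynomial vector fields with coefficients of order $\eps$ which solve~\eqref{eq:infinitesimal} up to an error with vanishing $(m+1)$-jet. By Fact 2 this error can be removed without changing their values at $0$. We thus obtain a solution $(\xi_j',\eta_j')$ with the required bound.

The vector fields $\xi_j'-\xi_j$ and $\eta_j'-\eta_j$ are $h$-related, so $h$ intertwines their flows. For each $j$ in turn, compose $\Psi_b$ and $\Phi_b$ on the left with these flows at time $b_j$. This preserves~\eqref{eq:trivial} and replaces $(\xi_j,\eta_j)$ by $(\xi_j',\eta_j')$, which proves the claim.

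Now put
$$
   \Phi(b):=\Phi_b(b),\qquad\Psi(x):=\Psi_{\tilde f(x)}(z(x)).
$$
Equations~\eqref{eq:normal} and~\eqref{eq:trivial} give $\Phi\circ\tilde f=h\circ\Psi$. By the claim, $d\Phi(0)$ is $C\eps$-close to the identity and $d\Psi(x_0)$ is $C\eps$-close to $dz$. So $\Phi$ and $\Psi$ are charts of the required kind.
\end{proof}

\section{Independence of the choices}\label{sec:indep}

\begin{proof}[Proof of Theorem~\ref{thm:indep} (a)]
Each fibre $f^{-1}(y)$ is finite, so there is a $1$-form $\lambda_y$ on $X$ such that $d\lambda_y$ tames $K$ along it. Then $d\lambda_y$ tames $K$ over a neighbourhood of $y$. Take a finite partition of unity $\rho_j$ on $\CP^n$ subordinate to these neighbourhoods, and put $\lambda:=\sum_j(\rho_j\circ f)\lambda_{y_j}$. For $0\neq v\in\ker df$ we have $Kv\in\ker df$, and hence
$$
   d\lambda(v,Kv)=\sum_j(\rho_j\circ f)\,d\lambda_{y_j}(v,Kv)>0.
$$
For all other $v\neq0$ we have $f^*\FS(v,Kv)>0$. By compactness of the unit sphere bundle, $f^*\FS+t\,d\lambda$ tames $K$ for small $t>0$.

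The closed forms in this class that tame $K$ form a convex set, so they are isotopic by Moser's theorem. Since taming is an open condition, the isotopy class is constant under deformations.
\end{proof}

For part (b) we first consider the choices made in Section~\ref{sec:fibre}. From now on $m=n$, so that $U=X$.

\begin{lemma}\label{lem:family}
Let $s_\tau$ be an admissible family. Then for large $D$ the coverings obtained from $s_0$ and $s_1$ are deformation equivalent, whatever choices are made in Section~\ref{sec:fibre}.
\end{lemma}

\begin{proof}
The map $\tilde f$ is determined by $f$, $J$, the charts $\psi_c$, the radius $r_1$, the centre function $c$ and the cutoff function $\theta$. Suppose these vary in a bounded family. Then $\tilde f$, the local data $z$ and $F$, and the local pairs in Corollary~\ref{cor:straight} (a) depend smoothly on the parameter, with uniform estimates. Patching over $X\times[0,1]$ gives a deformation. Lemma~\ref{lem:linear} (b) also connects any two pairs $(K,I)$ that are $C\eps$-close to $(J,i)$ and belong to the same map. So it suffices to find a bounded family of choices.

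Note that a centre of mass of centre functions, with bounded weights that do not depend on $x$, is a centre function on their common domain.

Consider first two sets of choices for the same $f$. By Lemma~\ref{lem:centre} there is a third centre function, for a much smaller radius and of much smaller width. Starting from either set, deform $\theta$ linearly to a cutoff function adapted to this width. Then deform $c$ to the third centre function along geodesics, and decrease $r_1$ to a common small value. Finally, connect the two families of charts by interpolating the maps $\exp_c^{-1}\circ\psi_c$ linearly. This preserves (S2).

Now let $f_\tau=[s_\tau]$ vary. The proof of Lemma~\ref{lem:centre} is uniform in $\tau$, because limits are taken along arbitrary sequences $\tau_k$. It gives centre functions of a common width $\kappa$. Since the family is bounded, we have $\Om_{\kappa/2}(f_\tau)\subset\Om_\kappa(f_{\tau'})$ whenever $|\tau-\tau'|$ is less than a constant independent of $D$. Use a fixed partition of unity on $[0,1]$, finer than this constant, to take the centre of mass of finitely many of these centre functions. The result is a bounded family of centre functions of width $\kappa/2$. A bounded family of cutoff functions exists because $\nu(df_\tau)$ is uniformly Lipschitz in $(x,\tau)$.
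\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep} (b)]
Pulling back all data by a diffeomorphism isotopic to the identity deforms the covering. So we may assume that the two symplectic forms and the two line bundles agree.

Next we reduce to a single connection, as in~\cite{Au1}. The two connections on $L^D$ differ by an imaginary closed $1$-form. After a gauge transformation, this form lies in a fixed compact set of harmonic forms, so it is $O(\eps)$. The gauge transformation does not affect $[s]$, and a change of connection of order $\eps$ does not affect admissibility.

Let $s^0$ and $s^1$ be admissible for $J^0$ and $J^1$. Following~\cite{Au1}, join them by the family $s_\tau$ which first scales $s^0$ to zero, then moves $J^0$ to $J^1$, and then scales $s^1$ up from zero. By Proposition~\ref{prop:exist} there is a small perturbation $\sigma_\tau$ such that $s_\tau+\sigma_\tau$ is admissible. By Lemma~\ref{lem:adm-open} we can take it so small that the families $s^0+t\sigma_0$ and $s^1+t\sigma_1$, $t\in[0,1]$, are admissible too. Now apply Lemma~\ref{lem:family} to these three families.
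\end{proof}

\section{Contact manifolds}\label{sec:contact}

In this section we prove Theorem~\ref{thm:contact}. Let $\xi=\ker\alpha$, let $R_\alpha$ be the Reeb vector field, and fix a complex structure $J$ on $\xi$ compatible with $d\alpha$.

{\bf Sections. }
As in~\cite{IMP}, we use the trivial line bundle with the connection $d-2\pi iD\alpha$ and the metric $D(d\alpha(\cdot,J\cdot)+\alpha^2)$. A map $s:M\to\C^{n+1}$ is asymptotically holomorphic if it is bounded with respect to this connection and metric, and the antilinear part of $\nabla s|_\xi$ is $O(\eps)$.

Darboux's theorem for contact forms, with parameters, gives a smooth family of charts $\xi_c\oplus\R R_\alpha\to M$, defined near $0$ and tangent to the identity, in which $\alpha$ is standard. After rescaling we obtain coordinates $(z,t)\in\C^n\times\R$ around $c$ with
$$
   D\alpha=\eps^{-1}dt+\tfrac12\sum_j(x_jdy_j-y_jdx_j).
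$$
In the trivialization given by $e^{2\pi it/\eps}$, the connection has the same form as in Section~\ref{sec:sections}. We put
$$
   s^c(z,t):=e^{\pi|z|^2/2}e^{-2\pi it/\eps}s(z,t).
$$
On each fixed ball, $s^c$ is bounded and $\pb_zs^c=O(\eps)$. So limits are now smooth maps $h(z,t)$ that are holomorphic in $z$. A change of centres acts on $z$ as before and translates $t$.

The proof of Proposition~\ref{prop:exist} applies with $m=n$ and with $t\in[-1,1]$ in the role of $\tau$. There are two changes. We use the sections $\beta(\eps z,\eps t)w(z)e^{-\pi|z|^2/2-t^2}$ in the above trivialization, and the factor $e^{-t^2}$ changes the volume estimate only by a constant. Also, a ball of radius $R$ now contains up to $CR^{2n+1}$ points of $\Gamma$, so we take $\eta=R^{-2n-1}/C_2$. We obtain a map $s$ such that $h(\cdot,t)$ is good for every limit $h$ and every $t$. In particular, $|s|$ is bounded below.

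{\bf Passing to even dimension. }
Let $X:=M\times\R/\Z$, with coordinate $a$ on the second factor. Put $e_1:=\p_a$ and $e_2:=R_\alpha/D$. Extend $J$ by $Je_1=e_2$, and from now on use the metric
$$
   g_D:=D\,d\alpha(\cdot,J\cdot)+(D\alpha)^2+da^2.
$$
Around a point $(c,a_0)$ we use the complex coordinates
$$
   z\qquad\text{and}\qquad w:=a-a_0-|z|^2/4+it/\eps.
$$
In these coordinates $D\alpha=d\,{\rm Im}\,w+\frac12\sum(x_jdy_j-y_jdx_j)$ does not depend on $D$, and $dw=-\frac12\sum\bar z_jdz_j$ on $\xi$. It follows that $J=i+O(\eps)$, and that $g_D$ is a fixed metric up to $O(\eps)$.

These charts form a bounded family. To see this, write a change of unscaled Darboux charts as a function of the coordinates and of the position of the new centre. Its $z$-component vanishes at the origin. Its $t$-component has no term linear in the $z$-variables, because $\alpha$ is preserved. So both remain bounded when $z$ is scaled by $\eps$ and $t$ by $\eps^2$. Thus (S1) and (S2) hold.

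Let $N:=(\C^{n+1}\setminus0)/e^{2\pi\Z}$ and define $f:X\to N$ by $f:=e^{2\pi a}s$. In the chart above,
\begin{equation}\label{eq:contact-f}
   f=e^{2\pi(a_0+w)}\,s^c(z,\eps\,{\rm Im}\,w).
\end{equation}
So (S4) holds with $U=X$. The limits of $f$ are constant multiples of $e^{2\pi w}h(z,0)$. In suitable holomorphic coordinates such a map is the product of $[h(\cdot,0)]$ with the identity of $\C$. Hence it satisfies (G1) and (G2). Let $\tilde f$, $K$ and $I$ be given by Proposition~\ref{prop:straight} and Corollary~\ref{cor:straight}.

{\bf The covering. }
On $N$ consider the $1$-forms
$$
   \varrho:=\frac1{2\pi}d\log|y|,\qquad\alpha_\st:=\frac1{2\pi}\frac{{\rm Im}\sum_j\bar y_jdy_j}{|y|^2}
$$
and the vector fields $E_1:=2\pi y$ and $E_2:=iE_1$. The forms $(\varrho,\alpha_\st)$ are dual to $(E_1,E_2)$. The form $d\alpha_\st$ is the pullback of $\FS$, so it is nonnegative on complex lines and its kernel is spanned by $E_1$ and $E_2$. By~\eqref{eq:contact-f},
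\begin{equation}\label{eq:ej}
   d\tilde f(e_j)=E_j+O(\eps),\qquad j=1,2.
\end{equation}
On each circle $\{x\}\times\R/\Z$, the function $\frac1{2\pi}\log|\tilde f|$ with values in $\R/\Z$ therefore has positive derivative and degree one. So $\tilde M:=\tilde f^{-1}(S^{2n+1})$ is a graph over $M$. We identify it with $M$ and put $\varphi:=\tilde f|_{\tilde M}$. This map is open and has finite fibres, because the same holds for $\tilde f$. Its critical set is the union of the sets $R_r\cap\tilde M$.

By~\eqref{eq:est} and~\eqref{eq:contact-f}, the matrix in~\eqref{eq:df} satisfies $dA(e_1)=2\pi A+O(\eps)$ and $dA(e_2)=2\pi iA+O(\eps)$. At a point of $R_r$, the derivative of the map~\eqref{eq:schur} is thus of order $\eps$ on $e_1$ and $e_2$. Hence $TR_r$ is $C\eps$-close to $W\oplus\langle e_1,e_2\rangle$ for a complex subspace $W\subset\xi$. So $R_r$ is transverse to $\tilde M$, and the tangent space of the intersection, projected to $M$, is $C\eps$-close to $W\oplus\langle e_2\rangle$. Since $D\alpha$ and $D\,d\alpha$ are bounded, $R_r\cap\tilde M$ is a contact submanifold. Its codimension is $2r^2$.

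{\bf The contact condition. }
It remains to show that
$$
   \alpha_\tau:=(1-\tau)\tilde f^*\alpha_\st+\tau D\alpha
$$
restricts to a contact form on $\tilde M$ for all $0<\tau\leq1$. This means that $d\alpha_\tau$ is nondegenerate on $H:=\ker\tilde f^*\varrho\cap\ker\alpha_\tau$. The constants below do not depend on $\tau$.

By~\eqref{eq:ej}, the matrix of $(\tilde f^*\varrho,\alpha_\tau)$ on $(e_1,e_2)$ is $C\eps$-close to the identity. So $H$ is a complement of $\langle e_1,e_2\rangle$, and $|v|^2\leq CD\,d\alpha(v,Jv)$ for $v\in H$. Let $0\neq v\in H$, and put
$$
   u:=d\tilde f(v),\qquad\|v\|^2:=(1-\tau)|u|^2+\tau|v|^2>0.
$$
Note that $|u|\leq C\|v\|$, because $d\tilde f$ is bounded. We have $\varrho(u)=0$ and
$$
   (1-\tau)\,\alpha_\st(u)^2=\tau\,|D\alpha(v)|\,|\alpha_\st(u)|\leq C\tau|v|^2.
$$
Therefore
$$
   \|v\|^2\leq C\bigl[(1-\tau)\,d\alpha_\st(u,iu)+\tau D\,d\alpha(v,Jv)\bigr].
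$$
Replacing $i$ by $I$ and $J$ by $K$ changes the bracket by at most $C\eps\|v\|^2$. Since $Iu=d\tilde f(Kv)$, the bracket then becomes $d\alpha_\tau(v,Kv)$. So $d\alpha_\tau(v,Kv)\geq\|v\|^2/C$.

There are unique numbers $p_1,p_2$ such that $v':=Kv+p_1e_1+p_2e_2$ lies in $H$. They satisfy $|p_j|\leq C(|u|+\tau|v|)\leq C'\|v\|$. As $e_j\in\ker d\alpha$, equation~\eqref{eq:ej} gives $|d\alpha_\tau(v,e_j)|\leq C\eps|u|$. Altogether,
$$
   d\alpha_\tau(v,v')\geq(C^{-1}-C'\eps)\|v\|^2>0
$$
for large $D$. So $d\alpha_\tau$ is nondegenerate on $H$, and Theorem~\ref{thm:contact} is proved. \qed

\begin{thebibliography}{99}
\bibitem{AS} N.~Alon and J.~Spencer, {\em The probabilistic method}, 4th edition, Wiley (2016), Chapter 5.
\bibitem{Au1} D.~Auroux, {\em Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.
\bibitem{Au2} D.~Auroux, {\em Symplectic 4-manifolds as branched coverings of $\CP^2$}, Invent. Math. 139 (2000), 551--602.
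\bibitem{Au3} D.~Auroux, {\em Symplectic maps to projective spaces and symplectic invariants}, Turkish J. Math. 25 (2001), 1--42.
\bibitem{Au4} D.~Auroux, {\em Estimated transversality in symplectic geometry and projective maps}, in: Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific (2001), 1--30.
\bibitem{AK} D.~Auroux and L.~Katzarkov, {\em Branched coverings of $\CP^2$ and invariants of symplectic 4-manifolds}, Invent. Math. 142 (2000), 631--673.
\bibitem{CM} K.~Cieliebak and K.~Mohnke, {\em Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. 5 (2007), 281--356.
\bibitem{Do1} S.~Donaldson, {\em Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.
\bibitem{Do2} S.~Donaldson, {\em Lefschetz pencils on symplectic manifolds}, J. Differential Geom. 53 (1999), 205--236.
\bibitem{Gi} E.~Giroux, {\em G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol. II, 405--414.
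\bibitem{Go1} R.~Gompf, {\em Toward a topological characterization of symplectic manifolds}, J. Symplectic Geom. 2 (2004), 177--206.
\bibitem{Go2} R.~Gompf, {\em Symplectic structures from Lefschetz pencils in high dimensions}, Geom. Topol. Monogr. 7 (2004), 267--290.
\bibitem{Ho} L.~H\"ormander, {\em $L^2$ estimates and existence theorems for the $\pb$ operator}, Acta Math. 113 (1965), 89--152.
\bibitem{IMP} A.~Ibort, D.~Mart\'\i nez-Torres and F.~Presas, {\em On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. 56 (2000), 235--283.
\bibitem{Ka} H.~Karcher, {\em Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.
\bibitem{Ma} J.~Mather, {\em Stability of $C^\infty$ mappings IV, V, VI}, Publ. Math. IH\'ES 37 (1969), 223--248; Adv. Math. 4 (1970), 301--336; Lecture Notes in Math. 192 (1971), 207--253.
\bibitem{Mo} J.-P.~Mohsen, {\em Construction of negatively curved complete intersections}, Duke Math. J. 171 (2022), 1843--1878.
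\bibitem{MN} D.~Mond and J.~Nu\~no-Ballesteros, {\em Singularities of mappings}, Grundlehren Math. Wiss. 357, Springer (2020).
\bibitem{Th} W.~Thurston, {\em Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.
\bibitem{Vo} C.~Voisin, {\em On the Hilbert scheme of points of an almost complex fourfold}, Ann. Inst. Fourier 50 (2000), 689--722.
\bibitem{Wa} C.~T.~C.~Wall, {\em Finite determinacy of smooth map-germs}, Bull. London Math. Soc. 13 (1981), 481--539.
\bibitem{Wo} R.~Wongkew, {\em Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.
\end{thebibliography}
\end{document}
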